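\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{claim}{Claim}
\newcommand{\M}{\mathcal M}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\ec}{\epsilon_{\mathrm{can}}}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Sharp uniqueness and stability]{Sharp uniqueness and stability theorems for Ricci flow through singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We sharpen the uniqueness and stability theorems of Bamler and Kleiner for $3$-dimensional Ricci flow through singularities. For complete initial data, uniqueness persists if the canonical neighborhood scale $r(t)$ degenerates as $t\to0$, provided that $\int_0 dt/r(t)<\infty$. It fails for $r(t)=ct$. The strong stability estimate, which was known with the weight $|{\Rm}|^E$ for large $E$, holds for every $E\ge1$ and for no $E<1$.

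As applications, complete noncollapsed $3$-dimensional Ricci flows are determined by their initial data without any curvature bound, and the extinction time is a locally Lipschitz function of the initial metric.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
Kleiner and Lott \cite{KL2} constructed a Ricci flow through singularities from any compact Riemannian $3$-manifold. Bamler and Kleiner \cite{BK} proved that this flow is unique and depends continuously on its initial metric, as Perelman had expected. Their results have since been carried over to certain flows in higher dimensions \cite{Ha,BHZ}. This paper removes two restrictions in the $3$-dimensional theory.

The first concerns uniqueness. In \cite{BK}, canonical neighborhoods must exist below a fixed scale, all the way down to time $0$. This excludes most noncompact initial metrics of unbounded curvature, since such a metric need not resemble a $\kappa$-solution where its curvature is large. Flows through singularities with these initial data were constructed by Lai \cite{Lai}. Even if they are noncollapsed, one can only expect canonical neighborhoods below the scale $c\sqrt t$. We prove uniqueness when the scale degenerates at this rate, and also at rates up to a threshold where uniqueness breaks down.

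This has consequences for smooth flows. Uniqueness of complete Ricci flows is known under curvature bounds \cite{CZ,Ko}, including the bound $|{\Rm}|\le C/t$ treated by Lee \cite{Lee}. The strong uniqueness theorems of Chen \cite{Ch}, Lee \cite{Lee} and Huang--Peng \cite{HP} derive such a bound from assumptions on the initial metric, which include a lower Ricci bound. Our theorem applies to noncollapsed flows whose curvature may be unbounded at every time.

The second restriction concerns stability. The estimate in \cite{BK} compares two flows with an error proportional to $|{\Rm}|^E$, and the extension of the comparison map over Bryant caps forces $E$ to be large. Shifting a flow in time suggests that the correct exponent is $E=1$. We prove the estimate for this exponent and all larger ones.

\subsection{Background and setup}
We use the terminology of \cite[Sections 5, 6]{BK}. A \emph{Ricci flow spacetime} is a $4$-manifold $\M$ with a time function $t\ge0$, a vector field $\partial_t$ with $\partial_t t=1$, and metrics $g$ on the time-slices $\M_t$, such that $\partial\M=\M_0$ and $\mathcal L_{\partial_t}g=-2\Ric$. The curvature scale $\rho$ is comparable to $|{\Rm}|^{-1/2}$, and $\rho_1=\min\{\rho,1\}$.

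The spacetime is \emph{$(s,T)$-complete} if every path in $\M_{[0,T]}$ with $\inf\rho>s$ that is a finite length path in a time-slice, or a trajectory of $\pm\partial_t$, has an endpoint. It satisfies the \emph{$\eps$-canonical neighborhood assumption at scales $(r_1,r_2)$} if at each point with $r_1<\rho<r_2$ the time-slice is $\eps$-close, after rescaling, to a pointed time-slice of a $\kappa$-solution.

A \emph{(local) isometry} of spacetimes is a (local) diffeomorphism preserving $t$, $\partial_t$ and $g$. Let $\phi:U\to U'$ be a diffeomorphism between open subsets of $\M_0$ and $\M_0'$. An \emph{evolution of $\phi$} is a time-preserving diffeomorphism $\widehat\phi:\widehat U\to\widehat U'$ between open subsets of $\M_{[0,T]}$ and $\M'_{[0,T]}$ that equals $\phi$ on $U\cap\widehat U$ and whose inverse solves the harmonic map heat flow.

The following are the two theorems that we improve. We use both in our proofs.

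\begin{theorem}[{\cite[Theorem 1.3]{BK}}]\label{BKu}
There is an $\eps>0$ with the following property. If $\M,\M'$ are $(0,T)$-complete and satisfy the $\eps$-canonical neighborhood assumption at scales $(0,r)$ for a constant $r>0$, then each isometry $\M_0\to\M_0'$ extends uniquely to an isometry $\M_{[0,T]}\to\M'_{[0,T]}$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.7]{BK}}]\label{BKs}
There is an $\underline E<\infty$ such that for $E\ge\underline E$, $\delta>0$ and $T<\infty$ there are $\eps_*(E),\eps(\delta,T,E)>0$ with the following property. Let $0<s\le1$. Let $\M,\M'$ be $(\eps s,T)$-complete and satisfy the $\eps_*$-canonical neighborhood assumption at scales $(\eps s,1)$. Suppose that $\phi:U\to U'$ is as above, that this assumption holds on $U'$ at scales $(0,1)$, and that
\[
U\supset\M_0\cap\{|{\Rm}|<(\eps s)^{-2}\},\qquad |\phi^*g_0'-g_0|\le\eps s^{2E}(|{\Rm}|+1)^E .
\]
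Then $\phi$ has an evolution with
\[
\widehat U\supset\M_{[0,T]}\cap\{|{\Rm}|<s^{-2}\},\qquad |\widehat\phi^*g'-g|\le\delta s^{2E}(|{\Rm}|+1)^E .
\]
\end{theorem}

The original statement includes a supplement on the size of $\widehat U'$, which we neither use nor discuss.

\subsection{Statement of the main results}

\begin{theorem}[Uniqueness with a degenerating scale]\label{thmU}
There is a universal $\ec>0$ with the following property. Let $r:(0,\infty)\to(0,\infty)$ be nondecreasing with
\begin{equation}\label{dini}
\int_0^1\frac{dt}{r(t)}<\infty .
\end{equation}
Let $\M,\M'$ be $(0,T)$-complete Ricci flow spacetimes whose time-$t$-slices satisfy the $\ec$-canonical neighborhood assumption at scales $(0,r(t))$ for all $t>0$. Assume that $\M_0,\M_0'$ are complete connected Riemannian manifolds and that $\M_{[0,T]},\M'_{[0,T]}$ are connected.

Then each isometry $\phi:\M_0\to\M_0'$ extends uniquely to an isometry $\M_{[0,T]}\to\M'_{[0,T]}$.
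\end{theorem}

No curvature or volume bound is imposed on $\M_0$. Connectedness of the spacetimes is needed, because a closed hyperbolic manifold could otherwise expand out of a point at time $0$.

\begin{theorem}[Stability with the optimal exponent]\label{thmS}
For $E\ge1$ and $T<\infty$ there are $\ec(E)>0$ and $C(E,T)<\infty$ with the following property. Let $s>0$. Let $\M,\M'$ be $(s,T)$-complete and satisfy the $\ec$-canonical neighborhood assumption at scales $(s,1)$. Suppose that $\phi:U\to U'$ is as above, that this assumption holds on $U'$ at scales $(0,1)$, and that
\[
U\supset\M_0\cap\{\rho_1>s\},\qquad |\phi^*g_0'-g_0|\le(s/\rho_1)^{2E}.
\]
Then $\phi$ has an evolution with
\[
\widehat U\supset\M_{[0,T]}\cap\{\rho_1>Cs\},\qquad |\widehat\phi^*g'-g|\le C(s/\rho_1)^{2E}.
\]
\end{theorem}

Replacing $s$ by a constant multiple of $\eps^{1/2E}s$, we see that Theorem~\ref{BKs} holds with $\underline E=1$ and $\eps=c(E,T)\min\{\delta,1\}$. For $E=1$, an initial error $a$ causes an error of at most $Ca(|{\Rm}|+1)$ wherever this quantity is small.

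\begin{proposition}[Sharpness]\label{sharp}
Theorem~\ref{thmU}, which covers $r(t)=ct^\gamma$ for every $\gamma<1$, is false for $r(t)=ct$ with $c$ small. Theorem~\ref{thmS} is false for every $0<E<1$.
\end{proposition}

The first counterexample is Topping's contracting cusp \cite{To,TY}. We give two applications.

\begin{corollary}\label{corU}
Let $(g_t)$ and $(g'_t)$, $t\in[0,T]$, be smooth Ricci flows with complete time-slices on a connected $3$-manifold, with $g_0=g_0'$. Then $g_t=g'_t$ for all $t$ in each of the following cases:
\begin{enumerate}[label=(\alph*)]
\item Both flows are $\kappa$-noncollapsed at scales less than $1$, for some $\kappa>0$.
\item The scalar curvature of $g_0$ is bounded below, and $g_0$ satisfies a Sobolev inequality $\|f\|_{L^6}\le C\|f\|_{W^{1,2}}$ for $f\in C_c^\infty$.
\end{enumerate}
\end{corollary}

Part (b) follows from (a) and the entropy monotonicity in the recent preprint \cite{HP}. Nothing else in this paper depends on that preprint.

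\begin{corollary}\label{corS}
Let $\mathcal T(g)$ be the extinction time of the singular Ricci flow starting from a metric $g$ on a closed $3$-manifold. Each metric with $\mathcal T<\infty$ has a $C^2$-neighborhood on which $|\mathcal T(g_1)-\mathcal T(g_2)|\le C\|g_1-g_2\|_{C^0}$.
\end{corollary}

\subsection{A brief sketch of the proofs, and further discussion}
In Theorem~\ref{thmU}, the two flows are very close at small times, but only on compact sets. Theorem~\ref{BKs} needs closeness on an entire time-slice, so we need a local argument. We use an induction on the scale, whereas \cite{BK} use an induction on time. Given an almost isometry above a scale $s$, we correct it to a harmonic map heat flow. Its error then decays like a high power of $s/\rho$. This decay forces the canonical neighborhoods at scale $s$ in the two flows to match, so the map extends down to the scale $s/2$. Each step costs a distance of order $r(t)$ and gains a time of order $r(t)^2$. The total cost is finite by \eqref{dini}.

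In Theorem~\ref{thmS} we avoid extending maps over caps. We solve the Ricci--DeTurck equation on the thick part of $\M$ with Dirichlet conditions, under a barrier comparable to $(s/\rho_1)^{2E}$. This produces a third spacetime, which is close to $\M$ and has exactly the initial data of $\M'$. Theorem~\ref{BKs} compares it with $\M'$ at a negligible cost.

Several ingredients are taken from earlier work. The gauge is DeTurck's \cite{DT}. The barriers rest on the inequality of Anderson and Chow \cite{AC}, and their construction adapts the two limit arguments of \cite[Section 9]{BK}. Detecting the scale of a Bryant soliton from its conserved quantity is an idea from \cite[Section 10]{BK}. We use Brendle's classification of noncompact $\kappa$-solutions \cite{Br}. Local harmonic map heat flows were used for uniqueness in \cite{Lee}.

We do not settle the uniqueness of collapsed complete flows. Also, unlike Theorem~\ref{BKu}, Theorem~\ref{thmU} does not allow incomplete initial data.

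\section{Organization of the paper and conventions}
Sections~\ref{secPre} and~\ref{secPrep} collect tools, and Section~\ref{secBar} constructs the barriers. Sections~\ref{secRig} and~\ref{secInd} contain the induction for Theorem~\ref{thmU}; they are not needed for Theorem~\ref{thmS}. The main results are proved in Section~\ref{secMain}.

As in \cite{BK}, time-slices are orientable. Corollary~\ref{corU} reduces to this case by passing to a double cover. The letters $c,C$ denote positive constants that may change from line to line, and $a\approx b$ means $ca\le b\le Ca$. A condition $x\le\overline x(y)$ means that $x$ is small enough depending on $y$. We write $\Box=\partial_t-\Delta$. The point $x(t)$ is the point at time $t$ on the trajectory of $\partial_t$ through $x$. The backward parabolic ball $P(x,a)$ is \emph{unscathed} if $B(x,a)$ is relatively compact and survives backward for time $a^2$, or until time $0$. Local parabolic estimates are applied in exponential charts, so they need no injectivity radius bound.

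\section{Preliminaries}\label{secPre}

\subsection{Canonical neighborhoods}
Call $\M$ \emph{$s$-regular} if it is $(s,T)$-complete and satisfies the $\ec$-canonical neighborhood assumption at scales $(s,1)$. We then consider only times in $[0,T]$. Fix a smooth nondecreasing function $F_0$ that equals $6$ on $(-\infty,5]$ and the identity on $[7,\infty)$, and set $F=F_0(R)$. The following facts about $s$-regular spacetimes come from \cite[Lemmas 8.1, 8.4, 8.10]{BK} and the proof of \cite[Proposition 9.1]{BK}.

\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} Where $s<\rho<1$ we have $R=3\rho^{-2}$ and $|\nabla^j{\Rm}|\le C_j\rho^{-2-j}$, up to any fixed order if $\ec$ is small. Hence on $\{\rho>s\}$ we have $F\approx\rho_1^{-2}$, $|\nabla^jF|\le C_jF^{1+j/2}$ and $|\partial_tF|\le CF^2$. If $\rho_1(x)\ge Cs$, the forward and backward parabolic balls of radius $c\rho_1(x)$ at $x$ are unscathed, and $\rho_1$ is nearly constant on them.
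\item\label{P2} If $\ec\le\overline\eps(A)$ and $\rho_1(x)\ge C(A)s$, then $P(x,A\rho_1(x))$ is unscathed, and $\rho_1$ varies on it by a factor of at most $C(A)$.
\item\label{P3} Consider a sequence of pointed spacetimes along which $\ec$, $\rho(x)$ and $s/\rho(x)$ tend to $0$. The rescalings by $\rho(x)$ subconverge, backward in time from $x$, to a complete flow of bounded curvature whose time-slices are time-slices of $\kappa$-solutions. If this flow is ancient, it is a $\kappa$-solution. If the components of the base points are almost round, we first pass to their universal covers.
\end{enumerate}

By \cite{Br}, a noncompact $\kappa$-solution is the shrinking cylinder, a quotient of it, or a rescaled Bryant soliton. On a Bryant soliton with potential $f$,
\begin{equation}\label{bry1}
R+\tfrac14|{\Ric^{-1}\nabla R}|^2=R+|\nabla f|^2=R(\mathrm{tip}),\qquad \partial_tR=2\Ric(\nabla f,\nabla f).
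\end{equation}
At large distance $d$ from the tip, the orbits of $O(3)$ have diameter $\approx\sqrt d$, and
\begin{equation}\label{bry2}
R\approx d^{-1},\qquad \Ric\ge cd^{-2}g,\qquad |\nabla R|\ge cd^{-2}.
\end{equation}
See \cite[Lemma B.1]{BK}.

\subsection{Ricci--DeTurck flow and harmonic map heat flow}
For a time-preserving map $\psi$ between spacetimes, set
\[
h_\psi=\psi^*g'-g,\qquad X_\psi=d\psi(\partial_t)-\partial'_t,\qquad \tau_\psi=X_\psi-\Delta\psi .
\]
We call $\psi$ \emph{caloric} if it solves the harmonic map heat flow $\tau_\psi=0$.

A \emph{Ricci--DeTurck perturbation} on $\M$ is a solution of the system \cite[Appendix A.1]{BK}
\[
\nabla_{\partial_t}h=(g+h)^{ij}\nabla^2_{ij}h+2\Rm(h)+\Rm*h*h+\nabla h*\nabla h .
\]
Equivalently, $g+h$ is a Ricci flow with respect to the time vector field
\begin{equation}\label{newdt}
\partial_t+(g+h)^{ij}\big(\Gamma^{g}-\Gamma^{g+h}\big)_{ij}.
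\end{equation}
The identity map from this new spacetime to $\M$ is caloric. If $P(x,a)$ is unscathed, $a^2\le t(x)$, and $|{\Rm}|\le a^{-2}$ and $|h|$ is small on $P(x,a)$, then \cite[Lemma A.14]{BK} gives
\begin{equation}\label{interior}
a^j|\nabla^jh|(x)\le C_j\sup\nolimits_{P(x,a)}|h| .
\end{equation}

Let $V=2\max_{|h|=1}\Rm(h,h)\ge0$. By Kato's inequality, wherever $|h|$ is small and nonzero,
\begin{equation}\label{norm}
\partial_t|h|\le(g+h)^{ij}\nabla^2_{ij}|h|+V|h|+C|{\Rm}||h|^2+C\big|\nabla|h|\big|^2 .
\end{equation}
The Anderson--Chow inequality \cite{AC} states that
\begin{equation}\label{AC}
RV\le2|{\Ric}|^2=\Box R .
\end{equation}
It needs no sign condition on the curvature, and we recall why. If $h$ is diagonal with entries $x_i$, then $\Rm(h,h)=\langle\Ric,S\rangle$, where $S$ is diagonal with $S_{11}=x_1x_2+x_1x_3-x_2x_3$, and cyclically. Thus $R\Rm(h,h)\le\frac12(\tr S+\sqrt3|S|)|{\Ric}|^2$. This is at most $|h|^2|{\Ric}|^2$, because Schur's inequality gives
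\[
(2|h|^2-\tr S)^2-3|S|^2=4\sum\nolimits_{\mathrm{cyc}}x_1^2(x_1-x_2)(x_1-x_3)\ge0 .
\]

Now let $\varphi$ be caloric with $|h_\varphi|$ small. Then $-h_\varphi$ is a Ricci--DeTurck perturbation of the pulled back spacetime $(g^*,\partial_t^*)=(\varphi^*g',\varphi^*\partial_t')$, and $\Box=\partial_t^*-g^{ij}\nabla^{*2}_{ij}$ on functions. So by \eqref{norm}, for a suitable $C_0$ the function $f=\exp(C_0|h_\varphi|_{g^*})-1\approx|h_\varphi|$ satisfies
\begin{equation}\label{linear}
\Box f\le\big(V'\circ\varphi+C|h_\varphi|\,|{\Rm'}|\circ\varphi\big)f\qquad\text{where } f>0 .
\end{equation}

\subsection{Staircases}
A \emph{staircase} is a finite union of compact product domains with smooth boundary over consecutive time-intervals. Each compact subset of an open set $\Omega\subset\M_{[0,T]}$ lies in the relative interior of a staircase in $\Omega$. We solve linear parabolic equations on a staircase one interval at a time. We use zero lateral boundary values, and as initial values we use the previous solution, extended by zero. The comparison principle holds for these solutions.

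\section{Preparatory results}\label{secPrep}

\subsection{Distance distortion}
We need a version of Perelman's estimate \cite[Lemma 8.3]{Pe} for singular time-slices; compare \cite{Lai}.

\begin{lemma}\label{dist}
Let $\M$ be $0$-regular with $\ec\le\overline\eps$. If $x(t),y(t)$, $t\in[t_1,t_2]$, are trajectories of $\partial_t$ along which $\rho\ge1$, then
\[
d\big(x(t_1),y(t_1)\big)\le d\big(x(t_2),y(t_2)\big)+C(t_2-t_1).
\]
\end{lemma}

\begin{proof}
For $0<a\le1$ let $f=\frac12\log(1+aF)$ and $\widehat g=e^{2f}g$. Since $|\nabla\log F|\le CF^{1/2}$, the function $F$ is bounded along paths of finite $\widehat g$-length. So $\widehat g$ is complete on each time-slice. It follows that the $\widehat g$-distance $\widehat d(t)$ between $x(t)$ and $y(t)$ is continuous with values in $[0,\infty]$, and locally Lipschitz where it is finite.

Let $\gamma$ be a minimizing $\widehat g$-geodesic at a time where $\widehat d$ is differentiable, and let $v$ be its $g$-unit tangent. Then $\widehat d\,'=\int_\gamma(\partial_tf-\Ric(v,v))\,d\widehat s$. Let $\zeta$ be the minimum of $1$ and the $g$-arclength to the nearer end of $\gamma$. The second variation formula for $\widehat g$, with test function $e^f\zeta$, gives
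\[
\int_\gamma\zeta^2\,\widehat{\Ric}(v,v)\,d\widehat s\le2\int_\gamma\big(v\zeta+\zeta\, vf\big)^2d\widehat s .
\]
We have $|\widehat{\Ric}-\Ric|\le C(|\nabla^2f|+|\nabla f|^2)$, and $F\le C$ where $\zeta<1$. With $p=aF/(1+aF)$ we obtain
\begin{equation}\label{dhat}
\widehat d\,'\ge-C+\int_\gamma p\Big(\frac{\partial_tF}{2F}-C\frac{|\nabla^2F|}{F}-C\frac{|\nabla F|^2}{F^2}\Big)d\widehat s .
\end{equation}

We claim that the integrand is nonnegative where $F$ exceeds a universal constant. Otherwise blow up at a sequence of counterexamples with $F\to\infty$ and $\ec\to0$. The ends of $\gamma$ have $\rho\ge1$, so they escape to infinity. The limit is therefore a time-slice of a noncompact $\kappa$-solution, on which $(1-p_\infty+p_\infty R)g$ contains a line for some constant $p_\infty\in[0,1]$. This is impossible on the Bryant soliton and on the one-ended quotient of the cylinder. Indeed, a line would cross each distant cross-sectional sphere twice, while the diameter of such a sphere is much smaller than its distance from the base point. So the limit is the cylinder. There $\nabla R=0$ and $\partial_tR=R^2$, a contradiction.

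At the remaining points $p\le Ca$, so \eqref{dhat} gives $\widehat d\,'\ge-C-Ca\widehat d$. Integrate backward from $t_2$ and let $a\to0$.
\end{proof}

\begin{corollary}\label{nomerge}
If $\M$ is as in Lemma~\ref{dist}, then each component of $\M_{[0,T]}$ contains exactly one component of $\M_0$.
\end{corollary}

\begin{proof}
By \cite[Lemma 13.2]{BK}, each point $x$ is joined to $\M_0$ by a path on which $t$ is nonincreasing. We may take it to consist of finitely many trajectories and paths in time-slices. By Lemma~\ref{dist} and rescaling, two trajectories that lie in one component of a time-slice also do so at earlier times. So the component of $\M_0$ that is reached depends only on $x$. It is clearly a locally constant function of $x$.
\end{proof}

\subsection{Restoring the gauge}

\begin{lemma}\label{gauge}
If $A<\infty$ and $\eta\le\overline\eta(A)$, then the following holds. Let $\Omega'\subset\Omega$ be open subsets of $\M_{(0,T]}$ and let $\psi:\Omega\to\M'$ be smooth and time-preserving. Let $\nu,b$ be positive locally Lipschitz functions on $\Omega$. Assume:
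\begin{enumerate}[label=(\roman*)]
\item $|h_\psi|\le\eta$, $\ |\nabla d\psi|\le A\nu^{-1}$, $\ |\tau_\psi|\le\nu^{-2}b$ and $b\le\eta\nu$.
\item $\Box b\ge A^{-1}\nu^{-2}b$ weakly.
\item For $x\in\Omega'$ and $a=\nu(x)/A$, the parabolic balls $P(x,a)$ and $P(\psi(x),a)$ are unscathed and satisfy $|{\Rm}|\le a^{-2}$. The first lies in $\Omega$, and on it $\nu\ge a$ and $b\le Ab(x)$.
\end{enumerate}
Then there is a smooth spatial vector field $\xi$ along $\psi|_{\Omega'}$ with $|\xi|+\nu|\nabla\xi|\le C(A)b$ such that $\exp_\psi\xi$ is caloric.
\end{lemma}

\begin{proof}
Let $D_t=\nabla_t-\Ric'$ be the metric time derivative of vector fields along $\psi$. After applying $(d\exp)^{-1}$, the equation $\tau_{\exp_\psi\xi}=0$ becomes semilinear:
\begin{equation}\label{xi}
(D_t-\Delta)\xi=-\tau_\psi+\mathcal N(\xi,\nabla\xi),\qquad \mathcal N(0,0)=0 .
\end{equation}
The linear part of $\mathcal N$ is the difference of the traces of $\Rm'(\xi,d\psi)d\psi$ with respect to $g$ and $\psi^*g'$. So it is bounded by $C\eta\nu^{-2}|\xi|$. By (i), (iii) and Shi's estimates \cite{Sh}, the second derivatives of $\mathcal N$ are bounded at the scale $\nu$ on $\Omega'$.

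Fix a compact set $K\subset\Omega'$, and a staircase in $\Omega$ whose interior contains $P(x,c\nu(x))$ for all $x\in K$. Suppose that $|f|\le\nu^{-2}b$, and solve $(D_t-\Delta)\xi=1_Kf$ on the staircase with zero initial values. Kato's inequality and (ii) give $|\xi|\le Ab$. Interior $W^{2,p}$ estimates and (iii) then give
\[
\|\xi\|:=\sup\nolimits_K\,(|\xi|+\nu|\nabla\xi|)/b\le C_1(A).
\]
On the ball $\|\xi\|\le2C_1$ we have $|\mathcal N(\xi_1,\nabla\xi_1)-\mathcal N(\xi_2,\nabla\xi_2)|\le C\eta\nu^{-2}b\|\xi_1-\xi_2\|$ on $K$, because $b\le\eta\nu$. So for small $\eta$ the contraction principle solves \eqref{xi} with its right-hand side multiplied by $1_K$. The solution is smooth in the interior of $K$. Let $K$ exhaust $\Omega'$ and pass to a subsequential limit.
\end{proof}

\section{Barriers for the linearized equation}\label{secBar}

\begin{proposition}\label{barrier}
If
\[
E\ge1,\qquad \ec\le\overline\eps(E),\qquad H\ge\underline H(E),
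\]
then the following holds with constants depending only on $E$. Let $\M$ be $\ec s$-regular for some $0\le s\le1$. Then there is a smooth function $w=w_E$ on $\{\rho_1>s\}$ such that
\begin{enumerate}[label=(\alph*)]
\item $w\approx\rho_1^{-2E}$ and $\rho_1|\nabla w|+\rho_1^2|\nabla^2w|\le Cw$;
\item $(\Box-V+H)w\ge0$, and $(\Box-V+H)w\ge c\rho_1^{-2}w$ if $E>1$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $E=1$ take $w=F$. Assertion (b) follows from \eqref{AC} where $R\ge7$. Elsewhere $\Box F$ and $VF$ are bounded.

Let $E>1$. We may assume $s>0$, since the case $s=0$ follows by taking a limit. Set
\[
\mathcal D=\Box-2\langle\nabla\log F,\nabla\,\cdot\,\rangle,\qquad\text{so that}\qquad \Box(Fq)=q\,\Box F+F\,\mathcal Dq .
\]
Let $\chi$ be a cutoff function of $s^2F$ that equals $1$ on $\{\rho_1>s\}$ and is supported in $\{F\le Cs^{-2}\}$. For a constant $H_1>0$, solve
\begin{equation}\label{qeq}
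(\mathcal D+H_1)q=\chi F^E,\qquad q|_{t=0}=0,
\end{equation}
on an exhaustion of $\{\rho>\ec s\}$ by staircases, and pass to the monotone limit. By the maximum principle, $q$ is nonnegative and bounded, and $\sup q=\sup_{\operatorname{supp}\chi}q$. In particular $S=\sup F^{1-E}q$ is finite.

\begin{claim}
For a suitable $H_1=H_1(E)$ and small $\ec$ we have $S\le C(E)$.
\end{claim}

Otherwise there are examples with $H_1=k$, $\ec\le1/k$ and $S=S_k\ge k$. Pick $x_k$ with $q(x_k)>\frac12S_kF(x_k)^{E-1}$. Since $\sup q\le S_k(Cs^{-2})^{E-1}$, we have $F(x_k)\le Cs^{-2}$. So \ref{P2} applies at $x_k$ with radii tending to infinity.

Rescale the flow and $F$ so that $F(x_k)=1$, and shift time so that $t(x_k)=0$. Let $-T_k$ be the new initial time. The functions $q_k=q/(S_kF(x_k)^{E-1})$ then satisfy
\[
0\le q_k\le F^{E-1},\qquad q_k(x_k)>\tfrac12,\qquad(\mathcal D+\beta_k)q_k=S_k^{-1}\chi F^E ,
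\]
where $\beta_k$ is $k$ divided by the original value of $F(x_k)$.

On a parabolic ball of definite size, the distance $d$ to the central trajectory satisfies $\mathcal Dd^2\ge-C$ in the barrier sense. Comparison with $C(d^2+|t|)+C'/\beta_k$ gives $q_k(x_k)\le C'/\beta_k$. So $\beta_k$ is bounded. Hence the original values $F(x_k)$ tend to infinity, and \ref{P3} applies. Comparison with $Cd^2+C'(t+T_k)$ gives $q_k\le C'(t+T_k)$ near the initial time, locally uniformly in space. In particular $T_k\not\to0$.

In the limit we obtain a flow of bounded curvature on an interval $(-T_\infty,0]$, and on it a nonzero solution of
\[
(\mathcal D+\beta)q=0,\qquad 0\le q\le R^{E-1},
\]
where now $F=R$ and $\beta\ge0$. Both $q$ and $\nabla\log R$ are bounded. If $T_\infty<\infty$, then $q$ has zero initial values, and the maximum principle gives $q=0$. So the limit is a $\kappa$-solution.

Choose points at which $q$ tends to its supremum. Since $E>1$, the curvature $R$ is bounded below at these points. In a second limit based at them, $q$ attains a positive maximum at the final time. By the strong maximum principle it is constant. Then $R\ge c>0$ on a complete ancient flow of bounded curvature, which contradicts $\Box R\ge\frac23R^2$. This proves the claim.

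On $\{F\ge10\}$ we have $\rho<1$. So \ref{P1} and Schauder estimates give $|\nabla^jq|\le CF^{E-1+j/2}$ there for $j\le2$, up to $t=0$. Let $\zeta$ be a cutoff function of $F$ that vanishes for $F\le10$ and equals $1$ for $F\ge11$. Set
\[
w=F^E+K\zeta Fq .
\]
Then (a) holds. Where $F\ge11$, the relations \eqref{AC} and \eqref{qeq} give $(\Box-V+H_1)(Fq)\ge F^{E+1}$, while $(\Box-V)F^E\ge-CF^{E+1}$. So (b) holds there if $K$ is large and $H\ge H_1$. Where $F\le11$, the function $(\Box-V)w$ is bounded, so (b) holds if $H$ is large.
\end{proof}

\section{Rigidity of noncompact \texorpdfstring{$\kappa$}{kappa}-solutions}\label{secRig}

In this section and the next, spacetimes carry a smooth scale function $\sigma$, and the curvature and $\sigma$ obey scale invariant derivative bounds. On a $\kappa$-solution we take $\sigma=R^{-1/2}$. We use the spacetime metric $G=\sigma^{-2}g+\sigma^{-4}dt^2$, and we measure the error of a time-preserving map by
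\[
e_m(\psi)=\sum_{j=0}^m\sigma^j\big(|\nabla^jh_\psi|+\sigma|\nabla^jX_\psi|\big).
\]
If $e_2(\psi)$ is small, then $\sigma'\circ\psi\approx\sigma$.

Suppose that two maps with small errors take nearby values in a region of injectivity radius at least $c\sigma$. Write $\psi_2=\exp_{\psi_1}\xi$ and set
\[
J(\psi_1,\psi_2)=\sigma^{-1}|\xi|+|d\psi_1-d\psi_2|,
\]
where the differentials are compared by parallel transport. The tensor $\nabla d\psi$ is determined linearly by $\nabla h_\psi$. The time derivatives of $\psi$ and $d\psi$ are $X_\psi$ and $\nabla X_\psi$. Thus all first derivatives of the $1$-jet of $\psi$ are smooth functions of this $1$-jet and of the error terms. Subtracting these equations for $\psi_1$ and $\psi_2$, we obtain, as long as $J\le c$,
\begin{equation}\label{jet}
|dJ|_G\le C\big(J+e_1(\psi_1)+e_1(\psi_2)\big).
\end{equation}
Differentiating them gives the pointwise bound
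\begin{equation}\label{jet2}
\sum_{j\le m+1}\sigma^{j-1}|\nabla^j\xi|+\sum_{j\le m}\sigma^{j+1}|\nabla^jD_t\xi|\le C\big(J+e_m(\psi_1)+e_m(\psi_2)\big).
\end{equation}

\begin{proposition}\label{rigid}
There is a universal $N\ge4$ such that for each large $C_1$ there is a $C_2\ge C_1$ with the following property. Let $Z,Z'$ be $\kappa$-solutions on the same time-interval, with $Z$ noncompact. Let $\varphi:Z\cap\{\sigma>C_1\}\to Z'$ be time-preserving with $e_3(\varphi)\le C_1\sigma^{-2N}$. Then there is a local isometry $\iota:Z\to Z'$ with
\[
J(\varphi,\iota)\le C_2\sigma^{-2N}\qquad\text{on }\{\sigma>C_2\}.
\]
It is the only local isometry with $J(\varphi,\iota)=O(\sigma^{-2N})$ as $\sigma\to\infty$.
\end{proposition}

\begin{proof}
If $Z$ is a cylinder or its quotient, we lift $\varphi$ to the universal covers. The isometry found there is equivariant by uniqueness, so it descends.

\emph{Step 1. For each $y\in Z$ with $\sigma(y)$ large there is an isometry $\iota_y:Z\to Z'$ with $J(\varphi,\iota_y)(y)=O(\sigma(y)^{1-2N})$.} In this step the implied constants may depend on $Z$ and $Z'$. Note that $\varphi$ preserves $\Rm$ up to $O(\sigma^{-2-2N})$ and $\nabla R$ up to $O(\sigma^{-3-2N})$.

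Let $Z$ be the cylinder. At early times $\varphi$ is an almost isometric immersion of a complete manifold, hence a covering. So $Z'$ is a cylinder too. The difference $R^{-1}-R'^{-1}$ is then constant, and it is $O(\sigma^{2-2N})$ as $t\to-\infty$. So it vanishes, and $Z'$ is isometric to $Z$. Moreover $d\varphi$ preserves the kernel of $\Ric$ up to $O(\sigma^{-2N})$. This gives $\iota_y$.

Let $Z$ be a Bryant soliton. Then $\inf R'=0$ on each time-slice, so $Z'$ is a Bryant soliton too. By \eqref{bry2}, $|{\Ric^{-1}}|=O(\sigma^4)$. So $\varphi$ preserves the left-hand side of the first identity in \eqref{bry1} up to $O(\sigma^{2-2N})$. Hence the tip curvatures agree, and we may identify $Z'$ with $Z$. Since $|\nabla R|\ge c\sigma^{-4}$, the map $\varphi$ preserves the distance to the tip up to $O(\sigma^{2-2N})$ and the radial direction up to $O(\sigma^{1-2N})$. So we can take $\iota_y\in O(3)$.

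\emph{Step 2.} From each $x\in Z$ there starts a path $\gamma:[0,\infty)\to Z$, parametrized by $G$-arclength, such that
\begin{equation}\label{grow}
\sigma(\gamma(\lambda'))\ge ce^{c(\lambda'-\lambda)}\sigma(\gamma(\lambda))\qquad\text{for }\lambda'\ge\lambda ,
\end{equation}
with $c$ universal. On the cylinder, follow $-\partial_t$. On the Bryant soliton, first move radially out of the ball of radius $\sigma(\mathrm{tip})$ about the tip, and then follow $-\partial_t$. Outside this ball $-\partial_t\sigma^2\ge c$, by \eqref{bry1} and \eqref{bry2}. In both cases any two such paths remain at bounded $G$-distance from each other.

Let $\iota_i=\iota_{\gamma(i)}$. As long as $J$ stays small, \eqref{jet} and Gronwall's inequality give, for $\lambda\le i$,
\[
J(\varphi,\iota_i)(\gamma(\lambda))\le e^{Ci}\,O\big(\sigma(\gamma(i))^{1-2N}\big)+CC_1\int_\lambda^ie^{C(\lambda'-\lambda)}\sigma(\gamma(\lambda'))^{-2N}d\lambda' .
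\]
The constant $C$ is universal, so we can fix $N\ge4$ with $(2N-1)c>C$. By \eqref{grow}, the first term tends to $0$ as $i\to\infty$, and the second is at most $C_2\sigma(\gamma(\lambda))^{-2N}$ for large $C_2$. In particular $J$ does stay small if $\sigma(x)>C_2$ and $i$ is large. A subsequence of the $\iota_i$ therefore converges to an isometry $\iota$ that satisfies the asserted bound along $\gamma$.

Now suppose that two local isometries satisfy $J(\varphi,\cdot)=O(\sigma^{-2N})$, each along one of these paths. The paths stay at bounded distance, so by \eqref{jet} both satisfy this bound along the first path. Gronwall's inequality and \eqref{grow} then show that their $1$-jets agree along that path. So they coincide. This proves uniqueness and shows that $\iota$ does not depend on $x$.
\end{proof}

\section{Inductive step: halving the comparison scale}\label{secInd}

\subsection{Setup and statement of the main result}
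Let $\M,\M',\phi,r$ be as in Theorem~\ref{thmU}. We are free to decrease $r$. Replace it first by $\min\{r,c\sqrt t\}$, and then replace $1/r(t)$ by $2t^{-2}\int_0^tt'\,dt'/r(t')$. After a mollification in $\log t$, the function $r$ is smooth, still satisfies \eqref{dini}, and obeys
\begin{equation}\label{rreg}
r^2\le ct,\qquad 0\le tr'\le2r .
\end{equation}
By \eqref{dini} and monotonicity, $t/r(t)\to0$ as $t\to0$.

On both spacetimes define
\[
\sigma=r\,F_0(r^2R)^{-1/2}\approx\min\{\rho,r\}.
\]
Each slab $\M_{[t/2,2t]}$ is $0$-regular after rescaling by $r(t/2)$. So \ref{P1}--\ref{P3} apply at the scale $\sigma$, and Shi's estimates bound the derivatives of the curvature at this scale.

Fix $x_0\in\M_0$ and let $\ell(x)=d(x,x_0(t(x)))\in[0,\infty]$. Choose a small ball $B_0$ about $x_0$ and a time $T_0\le T/4$ such that $\overline B_0$ and $\phi(\overline B_0)$ survive until $T_0$, have diameter less than $1$, and satisfy $\rho\ge r$ until then. By Lemma~\ref{dist},
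\begin{equation}\label{past}
\ell\le\ell(x)+C(A)\sigma(x)\qquad\text{on }P(x,A\sigma(x)),
\end{equation}
provided that $\ec\le\overline\eps(A)$. For small $A=c$ we have $C(A)\le1$, and $\sigma\ge\sigma(x)/2$ on this ball.

Apply Proposition~\ref{barrier} on the slabs $\M_{[2^{-j-1},2^{-j+1}]}$, and combine the results by a partition of unity in $t$. The derivatives of this partition are $O(1/t)=O(r^{-2})$. For $E=\frac32,2,N$ we obtain functions $w_E$ on $\M_{(0,T_0)}$ with
\begin{equation}\label{wE}
w_E\approx\sigma^{-2E},\qquad \sigma|\nabla w_E|\le Cw_E,\qquad (\Box-V+H_0r^{-2})w_E\ge c\sigma^{-2}w_E .
\end{equation}

Let $\eta,\mu>0$ and $H\ge H_0\ge1$ be constants. A \emph{comparison scale} is a function
\begin{equation}\label{sdef}
s(t)=\lambda\,r(t)\exp\Big(-H\int_t^{T_0}r^{-2}\Big),\qquad\lambda>0 .
\end{equation}
By \eqref{rreg}, it satisfies $Hr^{-2}\le s'/s\le2Hr^{-2}$, and $s/r\to0$ as $t\to0$. Set
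\[
t_s=\sup\{t<T_0:s(t)<\mu r(t)\},\qquad\Omega_s(a,D)=\{0<t<t_s,\ \sigma>as,\ \ell<D\}.
\]
For $D\ge1$, an \emph{$(s,D)$-comparison} is a smooth time-preserving map $\psi:\Omega_s(1,D)\to\M'$ with
\[
e_3(\psi)\le\eta(s/\sigma)^4,\qquad\lim_{t\to0}\psi(x(t))=\phi(x)\quad\text{for }x\in B_0 .
\]
It need not be injective.

\begin{proposition}\label{step}
There are universal constants $\eta,\mu,H,\Lambda,\ec$ with the following property. If there is an $(s,D)$-comparison and $D-\Lambda r(t_s)\ge1$, then there is an $(s/2,D-\Lambda r(t_s))$-comparison.
\end{proposition}

The proof occupies the rest of this section. Let $\psi$ be the given comparison, and write $\bar r=r(t_s)$ and $\Omega=\Omega_s$. The constants are chosen in the order
\[
\eta,\quad\eta',\quad\beta,\quad L,\quad\delta,\quad A,\quad(\mu,\Lambda,\ec),\qquad\text{and then}\quad H=\beta\mu^{-2}.
\]
Since $s$ is increasing, estimates on backward parabolic balls do not depend on $H$.

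\subsection{Improving the error at large scales}
Apply Lemma~\ref{gauge} with $\nu=\sigma$ and $b=C\eta s^4w_{3/2}$. Hypothesis (ii) follows from \eqref{wE} and $V\ge0$. Hypothesis (iii) holds on $\Omega(2,D-\bar r)$ by \eqref{past}. If $\eta$ is small, we obtain on this set a caloric map $\varphi=\exp_\psi\xi$ with
\[
|h_\varphi|+\sigma^{-1}|\xi|\le C\eta(s/\sigma)^4 .
\]
As $d\varphi$ is bounded, interior estimates for caloric maps give $|X_\varphi|\le C/\sigma$. So small parabolic balls of the pulled back spacetime lie in those of $\M$, and \eqref{interior} applies to $-h_\varphi$. Since $X_\varphi=\Delta\varphi$ is linear in $\nabla h_\varphi$, we obtain
\begin{equation}\label{e5}
e_5(\varphi)(x)\le C\sup\nolimits_{P(x,c\sigma(x))}|h_\varphi|\qquad\text{for }x\in\Omega(4,D-2\bar r).
\end{equation}
In particular $|V'\circ\varphi-V|\le C\eta\sigma^{-2}$ on this set. So the function $f\approx|h_\varphi|$ from \eqref{linear} is a subsolution there of
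\[
\mathcal A=\Box-V-C\eta\sigma^{-2}.
\]
We fix $\eta$ so small that, by \eqref{wE}, $\mathcal A(s^{2E}w_E)\ge c\sigma^{-2}s^{2E}w_E$ for $E=2$ and $E=N$.

Choose a universal $K$ such that $f\le Ks^{2N}w_N$ where $\sigma\le8s$, and set
\[
Q=\frac{(f-Ks^{2N}w_N)_+}{s^4w_2}\le C .
\]
The numerator is a subsolution of $\mathcal A$. Let $x\in\Omega(8,D-3\bar r)$. Let $\zeta$ be a cutoff function on $P=P(x,c\sigma(x))$, with scale invariant derivative bounds, that equals $1$ at $x$ and vanishes on the parabolic boundary. For a small universal $c'$, the function $(1-c'\zeta)s^4w_2$ is still a supersolution. Hence $Q(x)\le(1-c')\sup_PQ$. Since $Q=0$ where $\sigma\le8s$, iteration and \eqref{past} give $Q\le C(1-c')^j$ on $\Omega(4,D-j\bar r)$. With \eqref{e5}, we conclude that
\begin{equation}\label{decay}
e_5(\varphi)\le C_1(s/\sigma)^{2N}+Ce^{-c\Lambda}(s/\sigma)^4\qquad\text{on }\Omega(8,D-\tfrac12\Lambda\bar r).
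\end{equation}
Here $C_1\ge8$ is a large universal constant. Let $C_2$ be the corresponding constant from Proposition~\ref{rigid}.

\subsection{Extending the map to smaller scales}

\begin{lemma}\label{extend}
Given $\eta'>0$ and $\beta\ge1$, the following holds if $\mu,\Lambda^{-1},\ec$ are small enough. There is a smooth time-preserving map $\widetilde\psi:\Omega(\frac14,D-(\Lambda-1)\bar r)\to\M'$ with $e_5(\widetilde\psi)\le\eta'(s/\sigma)^4$ that agrees with $\varphi$ on the trajectories through $B_0$.
\end{lemma}

\begin{proof}
Let $L\ge2C_2$ and $\delta>0$ be constants to be determined, and set
\[
Y=\Omega(\tfrac14,D-(\Lambda-1)\bar r)\cap\{\sigma<3Ls\}.
\]
For $x\in Y$ write $s_x=s(t(x))$. Let $B_x$ be the $G$-ball of a small universal radius $c$ about $x$, and let $x^+=x(t(x)+2c\sigma^2(x))$. For $A\ge1$ we have $B_x\subset P(x^+,A\sigma(x))$.

Call a time-preserving map $\iota:P(x^+,A\sigma(x))\to\M'$ an \emph{$A$-model at $x$} if $e_5(\iota)\le1/A$ and
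\begin{equation}\label{model}
J(\varphi,\iota)\le2C_2(s_x/\sigma)^{2N}\qquad\text{wherever }t\le t(x)\text{ and }\sigma\ge2C_2s_x .
\end{equation}
By \eqref{past}, the estimate \eqref{decay} holds at these points if $\Lambda$ is large depending on $A$.

\begin{claim}
If $A$ is large and then $\mu,\Lambda^{-1},\ec$ are small, there is an $A$-model $\iota_x$ at each $x\in Y$, and $J(\iota_x,\iota_{x'})\le\delta$ on $B_x\cap B_{x'}$ for all $x,x'\in Y$.
\end{claim}

Consider any sequence of examples $x_i\in Y$ with $\mu,\Lambda^{-1},\ec\to0$. Rescale so that $s_{x_i}=1$, and shift time so that $t(x_i)=0$. Then $\frac14<\sigma(x_i)<3L$ and $r\to\infty$. By \ref{P3} and \eqref{rreg}, the spacetimes based at $x_i^+$ subconverge to a $\kappa$-solution $Z$ on an interval $(-\infty,t^+]$. The component of $x_i$ in its time-slice contains a point of the trajectory of $x_0$, where $\sigma\to\infty$. So this component is not almost round, and $Z$ is noncompact.

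Pick $y\in Z$ with $t(y)\le0$ and $\sigma(y)$ very large. The Ricci tensor at $y$ is close to that of a cylinder. By \eqref{decay}, the same holds at the images of $y$ under the maps $\varphi_i$, and the scales there are comparable to $\sigma(y)$. So the target spacetimes, based at these images, subconverge to a $\kappa$-solution $Z'$ on $(-\infty,t(y)]$, without passing to covers. The maps $\varphi_i$ subconverge on the connected set $\{\sigma>C_1,\ t\le t(y)\}$. By \eqref{decay}, the limit $\varphi_\infty$ satisfies the hypothesis of Proposition~\ref{rigid}. Let $\iota$ be the resulting local isometry.

By \ref{P1} and \ref{P3}, the convergence to $Z'$ extends forward by a definite amount of time as long as the scale on the base trajectory stays bounded below. By uniqueness of complete flows of bounded curvature \cite{CZ}, the local isometry $\iota$ extends along with it, and this in turn bounds the scale from below. Hence $Z'$ and $\iota$ extend to time $t^+$, and $\varphi_\infty$ extends to $\{\sigma>C_1,\ t\le0\}$. A second application of Proposition~\ref{rigid}, with its uniqueness assertion, gives $J(\varphi_\infty,\iota)\le C_2\sigma^{-2N}$ on $\{\sigma>C_2,\ t\le0\}$.

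Transfer $\iota$ back to the sequence by the diffeomorphisms that realize the two convergences. For any fixed $A$ and large $i$, this gives an $A$-model at $x_i$. Since the sequence was arbitrary, $A$-models exist once $\mu,\Lambda^{-1},\ec$ are small depending on $A$ and $L$.

Suppose next that the second assertion fails along a sequence with $A\to\infty$ and $\mu,\Lambda^{-1},\ec\to0$, for models at $x_i$ and $x_i'$ with $t(x_i')\le t(x_i)$. Take the limit as above. Both sequences of models subconverge to local isometries $Z\to Z'$ on their common time-interval. By \eqref{model}, both limits satisfy $J(\varphi_\infty,\cdot)=O(\sigma^{-2N})$ for $t<\lim t(x_i')$. So they agree by Proposition~\ref{rigid}, a contradiction. This proves the claim. The limit argument also shows that the injectivity radius on the images $\iota_x(B_x)$ is at least $c\sigma$. We may assume that $1/A\le\delta$.

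Choose a maximal subset $\{x_j\}\subset Y$ that is $c/4$-separated with respect to $G$. The balls $B_{x_j}$ have bounded overlap. So $Y$ carries a subordinate partition of unity $\{\zeta_j\}$ with scale invariant derivative bounds. Let $\chi$ be a cutoff function of $\sigma/(Ls)$ that equals $1$ for $\sigma\le Ls$ and $0$ for $\sigma\ge2Ls$. Its spatial derivatives obey scale invariant bounds. One time derivative costs an additional factor of at most
\[
C(1+\sigma^2s'/s)\le C(1+L^2\mu^2H)\le C\beta L^2 .
\]

Define $\widetilde\psi(z)$ as the center of mass \cite{Ka}, in $\M'_{t(z)}$, of the points $\iota_{x_j}(z)$ with weights $\chi\zeta_j$ and the point $\varphi(z)$ with weight $1-\chi$. To estimate $\widetilde\psi$ at $z\in Y$, compare all maps involved with $\iota_z$. At $z$ we have $J(\iota_{x_j},\iota_z)\le\delta$. If $\sigma(z)\ge Ls$, then \eqref{model} gives $J(\varphi,\iota_z)\le2C_2L^{-2N}$ at $z$. So the center of mass is well defined, and \eqref{jet2} and \eqref{decay} give
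\[
e_5(\widetilde\psi)\le C\beta L^2\big(L^{-2N}+\delta+e^{-c\Lambda}\big)\qquad\text{where }\sigma\le2Ls .
\]
Where $\sigma\ge2Ls$ we have $\widetilde\psi=\varphi$, and \eqref{decay} applies. Since $2N\ge8$, we obtain $e_5(\widetilde\psi)\le\eta'(s/\sigma)^4$ in both regions by choosing first $L$ large, and then $\delta$ and $\Lambda^{-1}$ small. On the trajectories through $B_0$ we have $\sigma=r/\sqrt6>2Ls$ if $\mu$ is small.
\end{proof}

\subsection{Extending the map forward in time}
If $t_s=T_0$, then a restriction of $\widetilde\psi$ is the required comparison, provided that $\eta'\le\eta/16$. So assume that $t_s<T_0$. Then $s(t_s)=\mu\bar r$, and \eqref{sdef} gives $t_{s/2}-t_s\le C\bar r^2/H$.

Choose a smooth function $\vartheta(t)<t_s$ with $0\le\vartheta'\le1$ and $\vartheta(t)=t$ for $t\le t_s-\bar r^2/H$. At later times $s(t)\ge c\mu\bar r$. Hence
\begin{equation}\label{delay}
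0\le t-\vartheta(t)\le C\beta^{-1}s(t)^2\qquad\text{for }t<t_{s/2}.
\end{equation}
For $x\in\Omega_{s/2}(1,D-\Lambda\bar r)$ and $t=t(x)$, set
\[
y=x(\vartheta(t)),\qquad \psi^+(x)=\big(\widetilde\psi(y)\big)(t).
\]
Since $\sigma(x)>s(t)/2$, the delay \eqref{delay} is much smaller than $\sigma^2(x)$ if $\beta$ is large. So both trajectories exist, and $y$ lies in the domain of $\widetilde\psi$ by \eqref{past}.

The field $X_{\psi^+}$ is $\vartheta'$ times the transport of $X_{\widetilde\psi}$ along $\partial_t'$. To estimate $h_{\psi^+}$, identify time-slices along the trajectories and consider the difference of the two Ricci flows from time $\vartheta(t)$ to time $t$. We use scale invariant norms of $3$-jets along the trajectory of $y$. At time $\vartheta(t)$, this difference and its first time derivative, which is a difference of Ricci tensors, are bounded by $Ce_5(\widetilde\psi)(y)$. Its second time derivative is bounded by $C$ throughout. Taylor's formula gives
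\[
e_3(\psi^+)(x)\le Ce_5(\widetilde\psi)(y)+C\Big(\frac{t-\vartheta(t)}{\sigma^2}\Big)^2\le C(\eta'+\beta^{-2})(s/\sigma)^4 .
\]
The constant $C$ is universal. So the right-hand side is at most $\eta(s/2\sigma)^4$ if $\eta'$ and $\beta^{-1}$ are small depending on $\eta$.

For small $t$, on the trajectories through $B_0$, the map $\psi^+$ equals $\varphi$ and so lies within distance $r(t)$ of $\psi$. It therefore has the required limit as $t\to0$. This proves Proposition~\ref{step}. \qed

\section{Proofs of the main results}\label{secMain}

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem~\ref{thmU}]
We may assume $T<\infty$. We use the setup of Section~\ref{secInd}, and let $s_k$ be the comparison scale with $\lambda=2^{-k}$, $k\in\mathbb Z$. Write $t_k=t_{s_k}$. Then $t_k\to0$ as $k\to-\infty$, and $t_k=T_0$ for large $k$.

\emph{Step 1. For each $D$ there is an $(s_k,D)$-comparison if $k$ is negative enough.} Since $\M_0$ is complete, $B(x_0,D+2)$ lies in a compact smooth domain $K$. For small times, $K$ and $\phi(K)$ survive, and $\{\ell<D\}$ is covered by the trajectories through $B(x_0,D+1)$. Solve the harmonic map heat flow on $K$ for a short time, with initial and boundary values $x(t)\mapsto\phi(x)(t)$. Call the solution $\psi$.

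The function $f$ from \eqref{linear} is bounded, vanishes at $t=0$, and satisfies $\Box f\le C_Df$. The Gaussian upper bound and \eqref{e5} give $e_3(\psi)\le C_De^{-c_D/t}$ on $\{\ell<D\}$ for small $t$. On the other hand, $\sigma\le r$, and $t/r(t)\to0$ implies $\int_t^{T_0}r^{-2}=o(1/t)$. So $s_k/\sigma\ge e^{-o(1/t)}$, uniformly for $k\le0$. Thus $\psi$ is an $(s_k,D)$-comparison once $t_k$ is small.

\emph{Step 2. Construction of an isometry on $\M^\circ=\{\ell<\infty,\ 0<t<T_0\}$.} If $t_k<T_0$, then $H\int_{t_{k-1}}^{t_k}r^{-2}=\log2$. By \eqref{rreg}, $r$ varies by a bounded factor on this interval. Therefore
\[
\sum_{k:\,t_k<T_0}r(t_k)\le CH\int_0^{T_0}\frac{dt}{r(t)}<\infty .
\]
Given $j\ge1$, we may thus start from Step 1 with $D=j+\Lambda\sum_{k<j}r(t_k)<\infty$. Finitely many applications of Proposition~\ref{step} produce an $(s_j,j)$-comparison $\psi_j$.

The domains of the $\psi_j$ exhaust $\M^\circ$, and $e_3(\psi_j)\le\eta(2^{-j}r/\sigma)^4$. Along the trajectories through $B_0$ we have $|X_{\psi_j}|\le C2^{-4j}/r$. Integrating from $t=0$ gives $\psi_j(x(t))\to\phi(x)(t)$ for $x\in B_0$. The maps $\psi_j$ have uniformly bounded differentials with respect to $G$ and $G'$. By \ref{P1}, the metric $G'$ is complete on each slab $\M'_{[t,T_0]}$ with $t>0$. So a subsequence converges to a local isometry $\Psi:\M^\circ\to\M'^\circ$ with
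\begin{equation}\label{germ}
\Psi(x(t))=\phi(x)(t)\qquad\text{for }x\in B_0,\ 0<t<T_0 .
\end{equation}
Here $\M'^\circ$ is defined using $\phi(x_0)$.

A local isometry of a connected spacetime is determined by its restriction to an open subset of one time-slice. Exchanging $\M$ and $\M'$ therefore yields an inverse of $\Psi$.

\emph{Step 3. Conclusion.} For $0<t<T_0$, let $\mathcal F_t$ be the component of $\M_{[t,T]}$ that contains $x_0(t)$, and define $\mathcal F_t'$ likewise. By Corollary~\ref{nomerge}, the initial time-slices of $\mathcal F_t$ and $\mathcal F_t'$ are $\M^\circ_t$ and $\M'^\circ_t$. From time $t$ on, the canonical neighborhood assumption holds at the fixed scales $(0,r(t))$. So Theorem~\ref{BKu} extends $\Psi|_{\M^\circ_t}$ to an isometry $\mathcal F_t\to\mathcal F_t'$.

These isometries are compatible by \eqref{germ}. Their domains and images exhaust $\M_{(0,T]}$ and $\M'_{(0,T]}$, because these sets are connected. We obtain an isometry $\M_{(0,T]}\to\M'_{(0,T]}$. It maps the trajectory through $x\in\M_0$ to a trajectory of bounded curvature, which has an initial point in $\M_0'$ by completeness. The resulting map $\M_0\to\M_0'$ is a local isometry that equals $\phi$ on $B_0$. So it equals $\phi$. This gives the extension, and it is unique by connectedness.
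\end{proof}

\subsection{Stability}

\begin{proof}[Proof of Theorem~\ref{thmS}]
Constants may now depend on $E$ and $T$. Let $E_*=\max\{E,\underline E,2\}$, and let $\eps_*=\eps_*(E_*)$ be as in Theorem~\ref{BKs}. The constant $\ec\le\eps_*$ will depend only on $E$. We choose large constants $A_0\ll A_1\ll\dots\ll A_6$ in turn, and set
\[
\Omega_i=\M_{[0,T]}\cap\{\rho_1>A_is\},\qquad \nu=\min\{\rho_1,\sqrt t\,\}.
\]
We may assume that $s$ is small, since otherwise $\{\rho_1>Cs\}$ is empty. If $A_0\ge1/\ec$, the functions from Proposition~\ref{barrier} are defined on $\Omega_0$.

\emph{Step 1. A Ricci--DeTurck perturbation with the prescribed initial values.} With $a=Cs^{2E}$, set
\[
u=ae^{Ht}w_E\quad\text{if }E>1,\qquad u=ae^{Ht}w_1+Ka^2e^{2Ht}w_2\quad\text{if }E=1 .
\]
For any $K$, if $A_0$ is large, then on $\Omega_0$ we have $2(s/\rho_1)^{2E}\le u\le2ae^{Ht}w_E$. Moreover $\delta:=\sup_{\Omega_0}u$ is as small as we wish.

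By Proposition~\ref{barrier}, $(\Box-V)u$ is at least $c\rho_1^{-2}u$ if $E>1$, and at least $cK\rho_1^{-2}u^2$ if $E=1$. On the other hand, $u|\nabla^2u|+|\nabla u|^2+|{\Rm}|u^2\le C\rho_1^{-2}u^2$, with $C$ independent of $K$. So for any given $C'$, choosing $K$ and then $A_0$ large gives
\begin{equation}\label{strict}
\Box u>Vu+C'\big(u|\nabla^2u|+|\nabla u|^2+|{\Rm}|u^2\big)\qquad\text{on }\Omega_0 .
\end{equation}
By \eqref{norm}, for large $C'$ the norm of a Ricci--DeTurck perturbation cannot touch $u$ from below for the first time at an interior point.

Take a staircase in $\Omega_0$ whose interior contains a given compact set. On each of its product domains, solve the Ricci--DeTurck equation with zero lateral values. As initial values use $h_0=\phi^*g_0'-g_0$ on the first domain, and the previous solution on the later ones. In each case multiply them by a cutoff function that equals $1$ near the compact set and is supported in the interiors of the domains involved.

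By \eqref{strict}, the bound $|h|<u$ is preserved. The solutions exist on the whole time-intervals, as in \cite{Sh}. Indeed, if $d$ is the distance to the lateral boundary, then \eqref{norm} and a barrier of the form $c(1-e^{-Cd})$ give $|h|\le Cd$, with constants depending on the staircase. Then \eqref{interior} bounds $\nabla h$ up to the boundary, and linear theory bounds the higher derivatives.

Now exhaust $\Omega_0$, and use the local derivative estimates up to $t=0$ from \cite[Lemma A.14]{BK}. We obtain a smooth Ricci--DeTurck perturbation $h$ on $\Omega_0$ with initial values $h_0$ and
\begin{equation}\label{hbound}
|h|\le u\le C(s/\rho_1)^{2E}.
\end{equation}
Let $\M''$ be the spacetime with metric $g''=g+h$ and time vector field $\partial_t''$ given by \eqref{newdt}. Since \eqref{strict} is an open condition, the construction works on an open neighborhood of $\Omega_0$ in $\M$. So $\M''$ may be taken to extend slightly past time $T$, as the conventions of \cite{BK} require.

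\emph{Step 2. The geometry of $\M''$.}

\begin{claim}
If $\ec,\delta$ are small depending on $E$ and $A_1$ is large, then $\rho_1''\approx\rho_1$ on $\Omega_1$. Moreover, for some $c_*>0$, the $\eps_*$-canonical neighborhood assumption holds in $\M''$ at all points of $\Omega_1$ with $\rho''\le c_*$.
\end{claim}

We work where $\rho_1$ exceeds a large multiple of $A_0s$. At $t=0$ we have $g''=\phi^*g'$, and we show first that $\rho_1''\approx\rho_1$ there. Otherwise take a sequence of counterexamples with $\ec,\delta\to0$, and rescale by the smaller of the two scales. By \ref{P1}, which holds on $U'$ by hypothesis, one metric then has bounded curvature derivatives and scale $1$ at the base point. The curvature of the other tends to $0$ on a ball of fixed radius. The bilipschitz constant between them tends to $1$. By \cite[Lemma 8.19]{BK}, the scales at the base points must then have the same limit, a contradiction.

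By \eqref{interior}, $|\nabla^jh|\le C_j\delta\nu^{-j}$. Hence
\begin{equation}\label{drift}
|\partial_t''-\partial_t|\le C\delta\nu^{-1},\qquad|{\Rm''}|\le C\nu^{-2}.
\end{equation}
The first bound is integrable at $t=0$. So small parabolic balls of $\M''$ are unscathed and lie in those of $\M$. We now use Chen's local estimate \cite[Theorem 3.1]{Ch}: if $|{\Rm}|\le K/t$ on relatively compact balls $B_t(x,a)$, and $|{\Rm}|\le a^{-2}$ on $B_0(x,a)$, then $|{\Rm}|(x,t)\le C(K)a^{-2}$. It improves the second bound to $|{\Rm''}|\le C\rho_1^{-2}$. Thus $\rho_1''\ge c\rho_1$.

For the remaining assertions it suffices to consider points $x$ where $\rho_1(x)$ is less than a small constant. Fix $L\gg1/\eps_*$. By \ref{P2}, the preceding bounds hold on $P(x,L\rho_1(x))$ if $A_1$ is large. Let $\theta>0$.

Suppose that $t(x)\le\theta\rho_1^2(x)$. The $\partial_t''$-trajectory through $x$ starts at a point $y\in\M_0$ with $\rho''(y)\approx\rho_1(x)$. So $\phi(y)$ has an $\ec$-canonical neighborhood in $\M_0'$. In particular, the first $L$ derivatives of $\Rm''$ obey scale invariant bounds on $B(y,cL\rho''(y))$. By Shi's estimates with initial derivative bounds \cite[Theorem 3.29]{MT}, such bounds persist on a ball of half the size. So the metric there changes by at most $C(L)\theta$, in the scale invariant $C^{L-2}$-norm, until time $t(x)$. For small $\theta=\theta(L)$, both assertions at $x$ follow from those at $\phi(y)$.

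Suppose that $t(x)>\theta\rho_1^2(x)$. Then $g''$ is $C(L,\theta)\delta$-close to $g$ in the same norm on $B(x,\frac12L\rho_1(x))$. For small $\delta$, both assertions follow from the canonical neighborhood assumption in $\M$. This proves the claim.

Restrict $\M''$ to $\Omega_1$. It is then $(CA_1s,T)$-complete. Indeed, consider a finite length path in a time-slice, or a trajectory of $\pm\partial_t''$, with $\inf\rho''>CA_1s$. On it $\rho_1>2A_1s$. By \eqref{drift} it has finite length with respect to $g+dt^2$. So by \ref{P1} it converges to a point of $\Omega_1$.

\emph{Step 3. Comparison of $\M''$ with $\M'$.} The map $\phi$ is an exact isometry from $\M_0''$ onto an open subset of $\M_0'$. Rescale by $c_*$ and apply Theorem~\ref{BKs} with the exponent $E_*$. We obtain an evolution $\Phi$ of $\phi$, from $\M''$ to $\M'$, that is defined on $\Omega_2$. The tensor $k=\Phi^*g'-g''$ is a Ricci--DeTurck perturbation on $\M''$, and
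\begin{equation}\label{kbound}
|k|\le(A_2s/\rho_1)^{2E_*}\le C(s/\rho_1)^{2E}\qquad\text{on }\Omega_2 .
\end{equation}
By \eqref{hbound} and \eqref{kbound}, the map $\Phi$ satisfies the asserted bound. It remains to make its inverse caloric as a map to $\M$.

\emph{Step 4. Correcting the gauge.} Let $\M^*$ be $\Omega_2$ with the metric $g^*=\Phi^*g'$ and the time vector field $\Phi^*\partial_t'$. Let $\psi:\M^*\to\M$ be the identity map. The identity maps $\M^*\to\M''$ and $\M''\to\M$ are caloric. So \eqref{newdt} gives
\[
\tau_\psi=\big((g'')^{ij}-(g^*)^{ij}\big)\big(\Gamma^g-\Gamma^{g''}\big)_{ij},\qquad\text{hence}\qquad|\tau_\psi|\le C|k|\,\nu^{-1}.
\]
Set
\[
b=C(A_2s)^{2E_*}e^{Ht}\min\big\{\sqrt t\,w_{E_*},\ w_{E_*-1/2}\big\}\approx\nu\,(A_2s/\rho_1)^{2E_*}.
\]
Each of the two branches satisfies $\Box b\ge c\nu^{-2}b$ where it realizes the minimum. For the first, this follows from Proposition~\ref{barrier} and $\partial_t\sqrt t=\sqrt t/2t$. The second realizes the minimum only where $\nu\approx\rho_1$.

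The heat operator of $\M^*$ is $\partial_t-(g^*)^{ij}\nabla^2_{ij}+\tau_\psi\cdot\nabla$. So by Proposition~\ref{barrier}(a), it satisfies the same inequality on $\Omega_3$ if $A_3$ is large. By \eqref{interior} for $h$ and $k$, the other hypotheses of Lemma~\ref{gauge} hold for the positive time parts of $\Omega_4\subset\Omega_3$, with $A$ independent of $A_3$. We obtain a caloric map $\chi=\exp\xi$ from $\Omega_4\subset\M^*$ to $\M$ with
\begin{equation}\label{xibound}
\nu^{-1}|\xi|+|\nabla\xi|\le C(A_2s/\rho_1)^{2E_*}.
\end{equation}
The coefficients of \eqref{xi} are smooth up to $t=0$, the field $\xi$ tends to $0$ there, and $\nabla\xi$ is bounded. So $\chi$ extends smoothly to $t=0$ by the identity.

By \eqref{xibound}, in the exponential chart of radius $c\rho_1$ about any point of $\Omega_5$, the map $\chi$ lifts to a map that is $C^1$-close to the identity. Hence $\chi$ is injective on $\Omega_5$, and $\chi(\Omega_5)\supset\Omega_6$. Set $\widehat\phi=\Phi\circ\chi^{-1}$ on $\widehat U=\Omega_6$. This is an evolution of $\phi$. By \eqref{hbound}, \eqref{kbound} and \eqref{xibound}, it satisfies $|\widehat\phi^*g'-g|\le C(s/\rho_1)^{2E}$.
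\end{proof}

\subsection{Sharpness and applications}

\begin{proof}[Proof of Proposition~\ref{sharp}]
Let $g_0$ be the complete hyperbolic metric on the punctured disk $B\setminus\{0\}$. By \cite[Theorems 1.1, 1.2, 1.4]{TY}, there is a complete Ricci flow on $B\times(0,T)$ that converges smoothly to $g_0$ away from the origin as $t\to0$. Its curvature is at most $Ct^{-2}$, and its conformal factor at the origin tends to infinity. By completeness, its scalar curvature is at least $-1/t$ \cite{Ch}.

Attach the initial time-slice $B\setminus\{0\}$ and take the product with a circle. The trajectories through the origin have unbounded curvature as $t\to0$, so this spacetime is $(0,T')$-complete for $T'<T$. It has no points with $\rho<ct$, so the canonical neighborhood assumption at scales $(0,ct)$ is vacuous. The product of $(1+2t)g_0$ with the circle has the same properties and the same initial time-slice. The two spacetimes are not isometric.

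For the second assertion, let $\M$ and $\M'$ be the round shrinking spheres starting from $g_{S^3}$ and $(1-a)g_{S^3}$, with $a=\frac12s^{2E}$. The hypotheses of Theorem~\ref{thmS} hold for $\phi=\operatorname{id}$. At time $(1-a)/4$ the flow $\M'$ is extinct, while $\rho^2=a/2$ on $\M$. If $E<1$ and $s$ is small, this exceeds $C^2s^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corU}]
(a) By Theorem~\ref{thmU}, it suffices to show that each flow satisfies the $\ec$-canonical neighborhood assumption at scales $(0,c\sqrt t)$. This is Perelman's canonical neighborhood theorem \cite[12.1]{Pe}, \cite[Theorem 52.7]{KL1}. Since the curvature may be unbounded, we use it in the localized form of \cite[12.2]{Pe}, \cite[Section 53]{KL1}, as follows.

Hamilton--Ivey pinching holds on all complete $3$-dimensional flows \cite{Ch,CXZ}. So if $t|{\Rm}|\to\infty$ along a sequence of points, then $tR\to\infty$ and the negative sectional curvatures are $o(R)$. Call a point \emph{bad} if it violates the conclusion of Perelman's theorem for a fixed accuracy $\eps\ll\ec$. Suppose that there are bad points $(x_i,t_i)$ with $A_i:=\frac1{10}t_iR(x_i,t_i)\to\infty$.

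Fix $x_0$ and write $Q_i=R(x_i,t_i)$. If the region
\[
t_i-A_iQ_i^{-1}\le t\le t_i,\qquad d_t(x_0,x)\le d_{t_i}(x_0,x_i)+A_iQ_i^{-1/2}
\]
contains a bad point with $R\ge2Q_i$, replace $(x_i,t_i)$ by it and repeat, keeping $A_i$ fixed. By completeness, $d_t(x_0,x)$ is a proper function on spacetime. So the process stays in a compact set and terminates, and we still have $t_iQ_i\to\infty$.

This is the point selection of \cite[12.2]{Pe}. The curvature near $x_0$ is bounded on $[0,T]$, and the blow-up argument given there shows that the rescalings at $(x_i,t_i)$ subconverge to a $\kappa$-solution. That argument depends on the distance to $x_0$ only through the noncollapsing constant, which is uniform here. So the points $(x_i,t_i)$ are not bad for large $i$, a contradiction.

(b) The hypotheses on $g_0$ imply a logarithmic Sobolev inequality. So Perelman's entropy $\mu(g_0,\tau)$ is bounded below for $0<\tau\le T+1$. Huang and Peng \cite{HP} prove that $\mu(g_t,\tau)\ge\mu(g_0,t+\tau)$ along every smooth complete Ricci flow whose initial scalar curvature is bounded below. By \cite[Section 4]{Pe}, both flows are therefore noncollapsed, and (a) applies.
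\end{proof}

\begin{proof}[Proof of Corollary~\ref{corS}]
Fix $T$ greater than the extinction time of the given metric. By \cite{KL2}, after one fixed rescaling, the flows starting from all metrics in a small $C^2$-neighborhood are $0$-regular. Moreover $R$ is proper and bounded below on their slabs $\M_{[0,T]}$.

Let $\M,\M'$ start from $g_1,g_2$. Apply Theorem~\ref{thmS} with $E=1$ and $s^2=C\|g_1-g_2\|_{C^0}$, and let $\tau=(Cs)^2$, where $C$ is now the constant of that theorem. Suppose that $\M_t\ne\emptyset$ and $\tau\le t\le T$. Since $R$ is proper, the maximum principle applies to $\Box R\ge\frac23R^2$. It gives a point of $\M_{t-\tau}$ with $R\le3/2\tau$. By \ref{P1}, this point has $\rho_1>Cs$, so it lies in $\widehat U$. Hence $\M'_{t-\tau}\ne\emptyset$.

Taking $g_2$ to be the given metric shows that all these flows become extinct before time $T$, if the neighborhood is small. For general $g_1,g_2$ we then get $\mathcal T(g_2)\ge\mathcal T(g_1)-\tau$, and the corollary follows by symmetry.
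\end{proof}

\end{document}
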